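\documentclass[10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P^1}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\lcm}{\operatorname{lcm}}

\title[Zieve's conjecture in degrees without small prime factors]
{Zieve's Conjecture on the Hurwitz Existence Problem in Degrees Without Small Prime Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zieve's conjecture predicts that a candidate branch datum over the sphere is realizable if each of its partitions has gcd one and their lcms do not form a Euclidean signature. We prove the conjecture, for every source genus and every number of branch points, in all degrees having no prime factor below an absolute constant. These degrees have positive density and include all powers of large primes. To our knowledge, the only infinite set of degrees settled before was the set of primes, by Song, Wen, and Zhang. The main tool is a \(p\)-adic completion theorem: a triple of degree \(d\) is realizable once a suitable piece of degree \(d-p\) has been realized, for some prime \(p>d/2\).
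\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A connected branched cover of the sphere of degree \(d\) determines one partition of \(d\) at each branch point. The Hurwitz existence problem is to decide which collections of partitions occur. The Riemann--Hurwitz formula must hold, but many collections satisfy it and still do not occur. We refer to Edmonds, Kulkarni, and Stong \cite{EKS} and to Petronio's survey \cite{Petronio} for background.

The problem is solved when one partition has a single part \cite{EKS} or two parts, by Pakovich \cite{Pakovich} and Baroni and Petronio \cite{BP}. The nonrealizable triples of degree less than \(32\) have been listed by computer \cite{Wang}. A general sufficient condition was conjectured by Zieve \cite[Section~3.9]{Petronio}. In September 2026, Song, Wen, and Zhang \cite{SWZ} proved that every candidate datum of prime degree is realizable, and Liu, Sun, Xu, Ye, and Zhou \cite{LSXYZ} reduced Zieve's conjecture in each degree to three branch points. In this paper we prove the conjecture for a set of degrees of positive density.

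\begin{definition}[Zieve-admissible datum]
Let \(\ell(\lambda)\) be the number of parts of a partition \(\lambda\). A \emph{candidate datum} of degree \(d\) and \emph{source genus} \(h\in\ZZ_{\ge0}\) is a tuple \(\Lambda=(\lambda_1,\ldots,\lambda_k)\) of partitions of \(d\), none equal to \([1^d]\), with
\[
 \sum_{i=1}^k\bigl(d-\ell(\lambda_i)\bigr)=2d-2+2h.
\]
It is \emph{realizable} if it lists the local degrees of a connected cover of \(\PP(\CC)\) over its branch points. It is \emph{Zieve-admissible} if \(\gcd\lambda_i=1\) for all \(i\) and \(\sum_i(1-1/\lcm\lambda_i)\ne2\).
\end{definition}

\begin{theorem}[Main theorem]\label{thm:main}
There is a constant \(C\) such that, if \(d\ge2\) has no prime factor smaller than \(C\), then every Zieve-admissible datum of degree \(d\) is realizable.
\end{theorem}

For three branch points we prove more. By a \emph{triple} we mean a candidate datum with \(k=3\), in which we now also allow \([1^d]\). A \emph{Latt\`es triple} is one with \(\lambda_i=[a_i,\ldots,a_i,1]\), where \((a_1,a_2,a_3)\) is \((3,3,3)\), \((2,4,4)\) or \((2,3,6)\) up to order.

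\begin{theorem}[Three branch points]\label{thm:three}
There is a constant \(C\) with the following property. Let \(\Lambda\) be a triple whose degree \(d\ge2\) has no prime factor smaller than \(C\). If \(h\ge1\), then \(\Lambda\) is realizable. If \(h=0\), every \(\lambda_i\) has gcd one, and \(\Lambda\) is not a Latt\`es triple, then \(\Lambda\) is realizable.
\end{theorem}

The Latt\`es triples must be excluded: they are realizable only when \(d\) is a norm from the Gaussian or Eisenstein integers, according to the type \cite{PP}. We obtain \(C\) by a compactness argument and do not compute it. We do not settle the conjecture in degrees that have a small prime factor.

\par\medskip
\noindent\textbf{The completion theorem.}\par\nopagebreak\smallskip
Let \(q_1,q_2,q_3\) be the branch points of a triple \(\Lambda\).

\begin{definition}[Partial realization]
A \emph{partial realization} of \(\Lambda\) is a cover \(Y\to\PP\), possibly disconnected and unbranched outside the \(q_i\), with a set of marked points lying over the \(q_i\). Every component must contain a marked point, and the local degrees at the unmarked points over \(q_i\) must form a submultiset of \(\lambda_i\). The \emph{cost} is the number of marked points minus \(\chi(Y)/2\). When \(h=0\), we allow \(Y\) to be empty.
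\end{definition}

For example, a union of spheres with one marked point on each has cost zero. No condition is imposed on the local degrees at the marked points.

\begin{theorem}[Completion]\label{thm:completion}
Let \(\Lambda\) be a triple of degree \(d\) and source genus \(h\), and let \(p\) be an odd prime with \(d/2<p\le d\). If \(\Lambda\) has a partial realization of degree \(d-p\) and cost at most \(h\), then \(\Lambda\) is realizable.
\end{theorem}

The case \(d=p\) is due to Song, Wen, and Zhang. From their paper we take the idea of building a cover out of an inseparable component of degree \(p\) and tails given by Henrio's moment equations \cite{Henrio}. This picture goes back to Raynaud \cite{Raynaud} and Wewers \cite{Wewers}. Here we attach an arbitrary partial realization to the tails, and we show that the zero sums which obstruct the tails can always be removed. We write down the inseparable component explicitly, so Wewers's lifting theorem is not needed.

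\par\medskip
\noindent\textbf{Proof strategy.}\par\nopagebreak\smallskip
Consider a sequence of counterexamples to Theorem~\ref{thm:three} along which the least prime factor of \(d\) tends to infinity. Let \(a_i\) be the smallest part that occurs in \(\lambda_i\) with multiplicity proportional to \(d\), and put \(a_i=\infty\) if there is none.

\medskip
\noindent\textbf{Case 1: \(\sum1/a_i\ne1\) or \(h\ge1\).}
Standard covers give partial realizations in all degrees that lie in a long interval and are divisible by a fixed \(M\). Since \(d\) is prime to \(M\), one of these degrees has the form \(d-p\).

\medskip
\noindent\textbf{Case 2: \(\sum1/a_i=1\) and \(h=0\).}
Suitable partial realizations may now fail to exist. In the \emph{cyclic case} \((1,\infty,\infty)\) and the \emph{dihedral case} \((2,2,\infty)\) we construct dessins directly. In the three \emph{Euclidean cases} we represent \(d\) by a quadratic form.

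\medskip
Section~\ref{sec:prelim} states the results that we quote and gives a construction of plane graphs. Section~\ref{sec:completion} proves Theorem~\ref{thm:completion}. The cyclic, dihedral and Euclidean cases occupy Sections~\ref{sec:cyclic}, \ref{sec:dihedral} and~\ref{sec:euclid}. Section~\ref{sec:proof} deduces Theorems~\ref{thm:three} and~\ref{thm:main}.

\section{Preliminaries and graph constructions}\label{sec:prelim}

We first state three known results. We then show how to divide the single face of a weighted tree into faces of prescribed sizes.

\subsection{Quoted results}

\begin{proposition}[Reduction to triples {\cite[Theorem~1.1]{LSXYZ}}]\label{prop:reduction}
Let \(d\ge2\). If all Zieve-admissible data of degree \(d\) with \(k=3\) are realizable, then so are those with \(k\ge4\).
\end{proposition}

A \emph{weighted graph} is a connected bipartite plane multigraph with positive weights on its edges. The weight of a vertex is the sum of the weights of its edges. If the weights are integers, we obtain a dessin \cite{LZ} on replacing each edge of weight \(w\) by \(w\) parallel edges. It realizes the genus-zero triple in which \(\lambda_2,\lambda_3\) list the vertex weights, while \(\lambda_1\) consists of ones and a part \(e\) for each face with \(2e\) sides.

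The next result is due to Boccara \cite{Boccara} and Zannier; see \cite[Theorem~3.1]{PZ}.

\begin{proposition}[Weighted trees]\label{prop:tree}
Let two partitions of \(n\) have \(v\) parts altogether, and let \(g\) be the gcd of all these parts. They are the vertex weights of a weighted tree with integer weights if and only if \(v\le n/g+1\).
\end{proposition}

\begin{proposition}[Quadratic forms {\cite[Theorem~1.2]{Sardari}}]\label{prop:forms}
Let \(Q\) be a nondegenerate integral quadratic form on \(\ZZ^n\), \(n\ge4\). Fix \(m\ge1\), \(x_0\in\ZZ^n\), and a neighbourhood \(B\) of a real point of \(\{Q=1\}\). Let \(d\) be a sufficiently large odd integer such that, for every prime \(l\), the equation \(Q(x)=d\) has a solution in \(x_0+m\ZZ_l^n\). Then it has a solution in \(x_0+m\ZZ^n\) with \(x/\sqrt d\in B\).
\end{proposition}

\subsection{Chains}\label{subsec:chains}

An edge is \emph{heavy} if its weight is at least \(20\), and \emph{light} otherwise.

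\begin{definition}[Decorated chain]
A \emph{chain} is a weighted tree with integer weights whose edges are ordered so that consecutive edges meet. We require every light edge to have a heavy successor. Unless it is the first edge, it must also have a heavy predecessor and be the middle edge of a path formed by the three. A \emph{decorated chain} is obtained by adding pendant edges. Each is assigned to a heavy edge that it meets, and an edge of weight \(w\) receives at most \(w/2\) of them.
\end{definition}

Fix \(L=1000\). A positive integer is \emph{small} if it is less than \(L\), and \emph{large} otherwise.

Suppose that two multisets have the same sum and that no nonempty proper submultisets of them have equal sums. Lay out each as consecutive intervals on the same segment. Join two intervals that overlap, with the length of the overlap as weight. This gives a weighted tree, the \emph{staircase}. If all members are large, it is a chain. Indeed, a light edge lies at the end of one interval and the start of another, and each neighbouring edge is either a whole interval or the rest of one of these two.

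To \emph{attach} a small number \(s\) to a large number \(z\) means to subtract \(s\) from \(z\) and to record a pendant edge of weight \(s\). We attach at most \(\lfloor z/L^2\rfloor\) numbers to \(z\). Hence the reduced value \(z'\) is at least \(\max(L,z/2)\), and
\begin{equation}\label{eq:room}
 t\text{ numbers with sum }S\text{ have room for at least }S/L^2-t\text{ attachments.}
\end{equation}
In our chains a vertex lies on at most two light edges. At a vertex of weight \(z'\) the heavy edges therefore have total weight at least \(z/3\). So its recorded edges can be assigned with at most \(w/4\) going to an edge of weight \(w\), and attachments always produce a decorated chain.

\begin{lemma}[Subdivision of the face]\label{lem:subdivide}
Let a decorated chain have \(n\) edges. Let \(e_1,\ldots,e_q\) be positive integers, at most four of them equal to \(1\), with \(\sum(e_i-1)=n-1\). Assume \(e_1\ge2\) if the first edge is light. Give each index \(i\) one of two colours. Then there is a weighted graph with the same vertices and vertex weights, and with faces \(F_1,\ldots,F_q\), such that:
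\begin{enumerate}[label=\textnormal{(\alph*)}]
\item \(F_i\) has \(2e_i\) sides;
\item the weight of an edge lies in \(\ZZ\) if the faces on its two sides have the same colour, and in \(\frac12+\ZZ\) otherwise;
\item \(F_i\) and \(F_{i+1}\) share an edge of weight \(c_i\in\{\frac12,1\}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Put \(c_i=1\) if \(i\) and \(i+1\) have the same colour, and \(c_i=\frac12\) otherwise. We draw the edges in order, following each heavy edge by the pendant edges assigned to it. At each moment there is a current face \(F_i\), and the latest heavy edge \(\epsilon\) of the chain lies on its boundary. We start from the first edge, or from the first two if the first is light. A new edge is drawn inside \(F_i\) and adds two sides to it.

As soon as \(F_i\) has \(2e_i\) sides, with \(i<q\), we close it by doubling \(\epsilon\). The copy bordering \(F_i\) gets weight \(c_i\). The other copy keeps the remaining weight and becomes \(\epsilon\). The bigon between them becomes \(F_{i+1}\).

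A light edge \(\epsilon'\) is drawn together with its successor \(\epsilon''\). This is possible unless \(F_i\) has \(2e_i-2\) sides. In that case, draw \(\epsilon'\), \(\epsilon''\) and a new edge of weight \(c_i\) so that they bound a quadrilateral with \(\epsilon\). Subtract \(c_i\) from the weights of \(\epsilon,\epsilon''\) and add it to that of \(\epsilon'\). Now \(F_i\) has \(2e_i\) sides, and the quadrilateral is the next current face. If bigons come next in the list, they are formed by further parallel copies of the new edge, with the same adjustment of weights.

Every step preserves the vertex weights and (b). A heavy edge of weight \(w\) loses at most \(1\) for each face closed at it or at a neighbouring light edge. There are at most \((w/2+1)+2+4<w\) such faces, so all weights stay positive.
\end{proof}

\section{Completion of partial realizations}\label{sec:completion}

We prove Theorem~\ref{thm:completion} by pasting rigid analytic covers along annuli. Let \(Y\) be the given partial realization, of degree \(n=d-p<p\). We work over a complete discretely valued field of characteristic zero with residue field \(\Fp\), making finite extensions when needed. A bar denotes reduction, and \((q_1,q_2,q_3)=(0,\infty,1)\).

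\subsection{Removing zero sums}

We allow \(Y\) to have \emph{auxiliary} branch points. The fibre over such a point has exactly one marked point, possibly unramified, and no other ramification. Cost is defined as before. Let \(E_i\) be the multiset formed by the parts of \(\lambda_i\) not used by the unmarked points over \(q_i\), and by the negatives of the local degrees at the marked points over \(q_i\). Its sum is \(p\). Put \(r_i=|E_i|\).

\begin{lemma}[Normal form]\label{lem:normal}
We may assume that no nonempty proper submultiset of any \(E_i\) has sum divisible by \(p\), and that the local degrees \(n_1,\ldots,n_N\) at the auxiliary marked points satisfy
\begin{equation}\label{eq:count}
 r_1+r_2+r_3+\sum_{j=1}^N(n_j+1)=p+2.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that \(E_i\) has a nonempty submultiset with sum zero. Take a minimal one, with \(u\) positive and \(v\) negative members. Let \(\sigma\) be the monodromy of \(Y\) at \(q_i\), and let \(\Omega\) be the union of the \(v\) marked cycles involved. The staircase on these numbers gives a factorization \(\sigma=\sigma'\tau\). Here \(\tau\) is a cycle of length \(u+v-1\) in \(\Omega\), the cycle lengths of \(\sigma'\) on \(\Omega\) are the \(u\) positive members, and \(\langle\sigma',\tau\rangle\) is transitive on \(\Omega\).

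Replace \(\sigma\) by \(\sigma'\), place \(\tau\) at a new auxiliary point, and mark its cycle in place of the \(v\) old ones. Every component still has a marked point. The number of marks drops by \(v-1\) and \(\chi(Y)\) drops by \(2v-2\), so the cost is unchanged. The chosen submultiset disappears from \(E_i\).

After finitely many steps no zero sum remains. All subsums of \(E_i\) lie strictly between \(-p\) and \(2p\), and a subsum \(p\) has complementary sum zero. This gives the first assertion.

Next, add auxiliary points with unramified marked points until the cost equals \(h\). Suppose that \(u_0\) unmarked and \(m_0\) marked points lie over the \(q_i\). Then
\[
 \chi(Y)=u_0+m_0-n-\sum(n_j-1),\qquad 2h=2m_0+2N-\chi(Y).
\]
Substituting these in \(\sum r_i=d+2-2h-u_0+m_0\) gives \eqref{eq:count}.
\end{proof}

\subsection{The central component}

Put \(y=x/(x-1)\). We shall choose integral points \(z_1,\ldots,z_N\) so that the \emph{centres} \(0,1,\infty,z_1,\ldots,z_N\) have distinct reductions. Their images under \(y^p\) are \(q_1,q_2,q_3\) and the points \(q'_j=y(z_j)^p\), which also have distinct reductions. If \(r_i=1\), we \emph{discard} the \(i\)th centre. At the other centres choose \(\varpi\) with \(\varpi^{r_i-1}=p\) or \(\varpi^{p+n_j}=p\), as appropriate. With \(t\) the coordinate on the target, use the local coordinates
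\[
 X=\frac x\varpi,\ \ \frac{x-1}\varpi,\ \ \frac1{\varpi x},\ \ \frac{x-z_j}\varpi,
 \qquad
 T=\frac t{\varpi^p},\ \ \frac1{\varpi^pt},\ \ \frac{t-1}{\varpi^p},\ \ \frac{t-q'_j}{\varpi^p}.
\]
Let \(U\) be the complement in \(\PP\) of the discs \(|X|\le1\), and \(W\) the complement of the discs \(|T|\le1\).

\begin{lemma}[Central function]\label{lem:central}
The \(z_j\) and a rational function \(f\) can be chosen so that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item \(f\colon U\to W\) is finite of degree \(p\). It is unramified except at the discarded centres, where it has local degree \(p\) and value \(q_i\).
\item At each remaining centre, \(|T\circ f|=|X|^p\) for \(1<|X|<|\varpi|^{-1}\). The reduction of \(T\circ f\), as a function of \(X\), is \(c_0X^p(1+c_1X^{1-r_i})^{\pm1}\) at the \(i\)th centre and \(c_0X^p+c_1X^{-n_j}\) at \(z_j\). The constants \(c_0,c_1\) depend on the centre and are nonzero.
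\end{enumerate}
\end{lemma}

\begin{proof}
All \(O\)-symbols refer to expansions at infinity. Define \(J\in\ZZ[1/x]\) by \((1-1/x)^p=1+pJ-x^{-p}\). Then \(\bar J=-\sum_{i=1}^{p-1}x^{-i}/i\), so
\[
 \bar J'=\frac1{x(x-1)}+O(x^{-p-1}).
\]
Put \(Q=x^{r_1-1}(x-1)^{r_2-1}\prod_j(w_jx-z_j)^{n_j}\). By \eqref{eq:count}, \(\deg Q\le p-r_3-N\). The coefficients of \(x^{-1},\ldots,x^{-N}\) in \(QJ\) are \(N\) sections of an ample line bundle on \((\PP)^N\), so they have a common zero \((w_j:z_j)_j\). Normalize it by \(\max(|w_j|,|z_j|)=1\). If \(P\) is the polynomial part of \(QJ\), then \(QJ=P+O(x^{-N-1})\). Consequently
\[
 \theta=(\bar P/\bar Q)'-\frac1{x(x-1)}=O(x^{-\deg\bar Q-N-2}).
\]
The function \(\theta\) is nonzero, since it has residue \(1\) at \(0\). It becomes a polynomial when multiplied by \(x(x-1)\bar Q\prod_\zeta(x-\zeta)\), where \(\zeta\) runs through the distinct roots of \(\bar Q\) other than \(0,1\). There must therefore be \(N\) such roots. So the centres have distinct reductions, we may take \(w_j=1\), and
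\[
 \theta=\frac c{x(x-1)\bar Q\prod_j(x-\bar z_j)},\qquad c\ne0.
\]
The pole orders of \(\theta\) show that \(\bar P\) is prime to \(\bar Q\). Moreover \(P/Q-J=O(x^{r_3-p-1})\). If \(r_3\ge2\), the order of \(\theta\) at infinity shows that the coefficient of \(x^{r_3-p-1}\) is a unit. Now set
\begin{equation}\label{eq:f}
 f=y^p\Bigl(1+p\frac PQ\Bigr),\qquad\text{so that}\qquad
 f-1=y^p\Bigl(x^{-p}+p\Bigl(\frac PQ-J\Bigr)\Bigr).
\end{equation}
These formulas give (b). At \(z_j\) one uses that \(y^p-y(z_j)^p-(y-y(z_j))^p\) is divisible by \(p(x-z_j)\).

Outside the residue classes of the remaining centres, \(f\) reduces to \(\bar y^p\). With (b), this shows that \(U\) is a connected component of \(f^{-1}(W)\), of degree \(p\). The function \(f'/f\) becomes a polynomial when multiplied by \(x(x-1)(Q+pP)\prod(x-z_j)\), which has degree \(p+2-r_3\). By \eqref{eq:f}, \(f'/f=O(x^{r_3-p-2})\), so that polynomial is constant. Thus \(f\) is ramified only at \(\infty\) and at its zeros and poles. Since \(|pP/Q|<1\) on \(U\), the only such points in \(U\) are the discarded centres. There \eqref{eq:f} gives local degree \(p\).
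\end{proof}

\subsection{Tails and pasting}

For \(\rho>1\) close to \(1\), write \(D=\{|T|<\rho\}\) and \(A=\{1<|T|<\rho\}\).

\begin{lemma}[Tails]\label{lem:tails}
At each centre that is not discarded there is a connected finite cover \(Z\to D\) with the following properties. At \(q'_j\) it is unramified. At \(q_i\) it is branched only over \(q_i\), and the local degrees there are the positive members of \(E_i\). Over \(A\), it is the disjoint union of a copy of \(U|_A\) and of one Kummer cover \(T=s^e\) for each marked point of \(Y\) over that branch point, \(e\) being its local degree.
\end{lemma}

\begin{proof}
At \(z_j\), let \(G=c_0X^p+c_1X^{-n_j}\), with the constants lifted arbitrarily.

At the \(i\)th centre write \(E_i=\{e_1,\ldots,e_r\}\), where \(2\le r\le p\). We use Henrio's equations
\[
 \sum_je_j\alpha_j^m=0\qquad(0\le m\le r-2).
\]
The equation for \(m=0\) is automatic. The others define a cone of dimension at least two in \(\Fp^{\,r}\), so there is a solution whose coordinates are not all equal. If they took fewer than \(r\) values, the Vandermonde determinant would give a proper zero sum modulo \(p\), contrary to Lemma~\ref{lem:normal}. Hence the \(\alpha_j\) are distinct, and for the same reason \(c=\sum e_j\alpha_j^{r-1}\ne0\). Lift them and put \(G=c_0\prod(X-\alpha_j)^{e_j}\). Then
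\[
 \frac{\bar G'}{\bar G}=\frac c{\prod(X-\alpha_j)},\qquad
 \bar G=c_0X^p\Bigl(1-\frac c{r-1}X^{1-r}+O(X^{-r})\Bigr).
\]
After scaling the \(\alpha_j\), the two displayed terms agree with those of \(\overline{T\circ f}\).

In both cases \(G\) and \(\bar G\) have the same degree. A critical point of \(G\) that is neither a pole nor one of the \(\alpha_j\) satisfies \(|X|>1\), and hence \(|G|>1\). Put \(Z=G^{-1}(D)\). It is the complement of disjoint closed discs, so it is connected, and it has the required branching. The finite poles of \(G\) have orders less than \(p\) and give the Kummer covers of \(A\).

It remains to identify the annulus at \(X=\infty\) with \(U|_A\). We first find \(\bar\psi\in X+\Fp[[1/X]]\) with \(\bar G(\bar\psi)=\overline{T\circ f}\). At \(z_j\) take \(\bar\psi=X\). At the \(i\)th centre, after division by \(c_0\), both functions have the form
\[
 F=X^p+c'X^e+O(X^{e-1}),\qquad 1\le e=p+1-r\le p-1,
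\]
with the same \(c'\ne0\). It suffices to solve \((X+\delta)^p+c'(X+\delta)^e=F\) for \(\delta\in\Fp[[1/X]]\). Divide by \(X^{e-1}\) and reduce modulo \(1/X\). The equation becomes \(c'e\delta=\text{const}\) if \(e\ge2\), and \(\delta^p+c'\delta=\text{const}\) if \(e=1\). Hensel's lemma applies in both cases.

The Laurent series with integral coefficients that converge on some annulus \(1<|X|<\rho\) form a henselian local ring with residue field \(\Fp((1/X))\) \cite[Section~15.1]{Kedlaya}. Since \(\bar G'\ne0\), the root \(\bar\psi\) lifts to a series \(\psi\) with \(G(\psi)=T\circ f\). On a thin annulus its term in \(X\) dominates, so \(\psi\) is the required isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:completion}]
By Riemann's existence theorem we may place the auxiliary branch points of \(Y\) at the \(q'_j\). The monodromy group of \(Y\) has order prime to \(p\), because \(n<p\), and the branch points have distinct reductions. By Grothendieck's specialization theorem \cite[Expos\'e~XIII]{SGA}, \(Y\) has good tame reduction. Over each disc \(D\) it is therefore a disjoint union of covers \(T=s^e\), one for each point of the central fibre.

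Over \(W\) take \(U\sqcup Y|_W\). Over each \(D\) take the tail \(Z\), together with the components of \(Y|_D\) that contain no marked point. By Lemma~\ref{lem:tails} these covers are isomorphic over the annuli \(A\). They paste to a finite cover of \(\PP\) of degree \(d\), which is algebraic by rigid GAGA. It is connected, since each component of \(Y|_W\) is joined to \(U\) through a tail. It is unbranched outside the \(q_i\) and has local degrees \(\lambda_i\) over \(q_i\). The existence of such a cover does not depend on the algebraically closed ground field of characteristic zero.
\end{proof}

A \emph{bad sequence} is a sequence of nonrealizable triples along which the least prime factor of \(d\) tends to infinity. We suppress the index and pass to subsequences freely.

\begin{corollary}[Two consequences]\label{cor:primes}
\leavevmode
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Every genus-zero triple of odd prime degree is realizable \cite{SWZ}.
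\item Fix \(M\ge1\) and \(0<\delta<\delta'<\frac12\). There is no bad sequence in which each triple has a partial realization of cost at most \(h\) in every degree \(n\in[\delta d,\delta'd]\) divisible by \(M\).
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), take \(Y\) empty. In (b), \(d\) is eventually prime to \(M\). The prime number theorem for arithmetic progressions then gives a prime \(p\equiv d\pmod M\) with \(d-p\in[\delta d,\delta'd]\).
\end{proof}

\section{The cyclic case}\label{sec:cyclic}

Here two partitions have few parts. We split their parts into balanced blocks and join the blocks by exchanging edges. The result holds in every degree.

\begin{proposition}[Two short partitions]\label{prop:cyclic}
A genus-zero triple is realizable if \(\ell(\lambda_2)+\ell(\lambda_3)\le d/L^2\) and the parts of \(\lambda_2\) and \(\lambda_3\) together have gcd one.
\end{proposition}

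\begin{proof}
By \eqref{eq:room}, we can attach the small parts of each of \(\lambda_2,\lambda_3\) to large parts of the other. Split the reduced large parts into minimal families in which the two partitions have equal sums. The staircases of these families, with their attachments, are decorated chains \(B_1,\ldots,B_r\). Let \(\nu\) be the smallest part of \(\lambda_2\) and \(\lambda_3\). If \(\nu>1\), choose a part \(y\) not divisible by \(\nu\). Number the chains so that \(\nu\) and \(y\) belong to the first two. Write \(|B_i|\) for the number of vertices.

We prove the following by induction on \(m\le r\). Let \(e_1,e_2\ge1\) and \(e_3,\ldots,e_q\ge2\) satisfy
\[
 \sum(e_i-1)=|B_1|+\cdots+|B_m|-2.
\]
Then the vertices of \(B_1,\ldots,B_m\) carry a weighted graph with integer weights and distinct faces \(F_i\) of \(2e_i\) sides, all other faces being bigons, in which \(F_1\) and \(F_2\) share an edge of weight \(1\). The proposition is the case where \(m=r\), \(e_1=e_2=1\), and the other \(e_i\) are the parts of \(\lambda_1\) greater than \(1\).

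For \(m=1\), use Lemma~\ref{lem:subdivide} with a single colour. Let \(m\ge2\), and assume \(e_1\le e_2\).

\emph{Case 1: exactly one \(e_i\) exceeds \(1\).}
A large part \(z\) and its attachments make up at most \(2z/L\) vertices. So the total edge weight is at least \(L/4\) times the number of vertices. If the gcd \(g\) of the vertex weights exceeds \(1\), it is a proper divisor of \(\nu\), and every vertex has weight at least \(2g\). In either case Proposition~\ref{prop:tree} gives a tree. Some edge has weight \(w\ge3\). Replacing it by parallel edges of weights \(1,1,w-2\) provides the required adjacent faces.

\emph{Case 2: at least two \(e_i\) exceed \(1\).}
Let \(j\) be the least index with \(e_{j-1}\ge2\) and \(\sum_{i\le j}(e_i-1)\ge|B_m|\). Since \(|B_m|\ge2\), there are integers \(1\le a<e_{j-1}\) and \(1\le b<e_j\) with
\[
 \sum_{i\le j-2}(e_i-1)+a+b=|B_m|.
\]
Apply Lemma~\ref{lem:subdivide} to \(B_m\) and the list \((e_1,\ldots,e_{j-2},a,b)\). Apply the induction hypothesis to \((e_{j-1}-a,e_j-b,e_{j+1},\ldots,e_q)\). An edge \(uv\) of weight \(1\) separates the last two faces of the first graph. An edge \(u'v'\) of weight \(1\) separates the first two faces of the second. Name the ends so that \(u,u'\) belong to \(\lambda_2\).

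Replace these two edges by \(uv'\) and \(u'v\). The result is a connected plane graph with the same vertex weights, in which the four faces have merged in pairs. After reflecting one graph if necessary, the merged faces have \(2e_{j-1}\) and \(2e_j\) sides. The new edges separate them, so \(F_1\) and \(F_2\) share an edge of weight \(1\) in all cases.
\end{proof}

\section{The dihedral case}\label{sec:dihedral}

Here almost all parts of \(\lambda_1\) and \(\lambda_2\) equal \(2\). We build a central graph on two vertices of odd degree. The other vertices are placed in further graphs, which we glue to the central one along temporary faces.

A \emph{metric graph} is a connected plane multigraph, with loops allowed, whose vertices have degree different from \(2\) and colour \(1\) or \(2\). Each edge has a positive length, lying in \(\ZZ\) if its ends have the same colour and in \(\frac12+\ZZ\) otherwise. We obtain a dessin by cutting the edges into segments of length \(\frac12\) at \emph{regular points} of alternating colours. It realizes the triple in which \(\lambda_3\) lists the perimeters of the faces, while for \(i=1,2\) the partition \(\lambda_i\) consists of twos and the degrees of the vertices of colour \(i\). We name a face by its perimeter, and we count its corners at vertices only. When all \(e_i\ge2\), the dual of the graph in Lemma~\ref{lem:subdivide} is a metric graph with vertex degrees \(2e_i\).

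\subsection{Rooted trees and graphs with two vertices}

Let \(z_1<z_2\le\cdots\le z_n\). Put \(w_1=z_1\) and \(w_i=z_i-w_{i-1}\), so that \(0<w_i<z_i\) for \(i\ge2\). The path with edge weights \(w_1,\ldots,w_n\), the last edge left hanging, has vertex weights \(z_1,\ldots,z_n\). We call it a \emph{rooted tree} with \emph{remainder} \(w_n\).

A multiset is \emph{pointed} if its minimum \(\nu\) occurs only once or fails to divide some member \(y\). Its \emph{witnesses} are \(\nu\) in the first case, and one copy each of \(\nu\) and \(y\) otherwise. We extend the construction to a multiset \(A\) in two situations.
\begin{enumerate}[label=(T\arabic*)]
\item \(A\) is pointed and has at most one small member. If \(\nu\) has multiplicity \(\mu\ge2\), hang copies of \(\nu\) on \(y\) as leaves. Use \(\lfloor y/\nu\rfloor\) copies if \(\mu\ge\lfloor y/\nu\rfloor\), and \(\mu-1\) copies otherwise. The reduced multiset has a unique minimum, and we form its path. The leaves are heavy edges, ordered just before the path edge that leaves \(y\).
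\item \(A\) has a small member, and there is room to attach all other small members to large ones. We do so and form the path, which starts at the remaining small member.
\end{enumerate}
In both cases the remainder is a signed sum of the members of \(A\), and a vertex \(z\) lies on at most \(2+z/L\) edges.

To \emph{deal} numbers into two multisets of prescribed sizes means to distribute them alternately, in decreasing order, until one multiset is full, and then to fill the other. A multiset that is dealt a small number has received at least every other large one.

\begin{lemma}[Two odd vertices]\label{lem:two}
Let \(a\ge b\ge0\), and let \(A\) be a multiset of \(a+b+1\) positive integers with odd sum \(S\). Assume one of the following:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \(a\le1\);
\item \(A\) is pointed and has at most one small member;
\item \(A\) has at least two small members and \(S\ge10L^2|A|\).
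\end{enumerate}
Then there is a metric graph with faces \(A\) and two vertices \(u,v\), of different colours and of degrees \(2a+1\) and \(2b+1\), in which each face \(z\) has at most \(6+2z/L\) corners.
\end{lemma}

\begin{proof}
(i) If the largest member \(z\) exceeds \(S/2\), join \(u,v\) by an edge of length \(z-S/2\) and let the other faces be bounded by loops. Otherwise \(A\) has three members, all less than \(S/2\). Then we use three edges from \(u\) to \(v\), of lengths \(S/2-z\) for \(z\in A\). With three faces, any two specified ones can be given corners at \(u\) and at \(v\), respectively. With two faces, both have corners at \(u\).

Now let \(a\ge2\). Suppose that \(A=A_u\sqcup A_v\sqcup\{z\}\), where \(A_u,A_v\) have \(a\) and \(b\) members and carry rooted trees with remainders \(w_u,w_v\). Apply (i) to \(w_u,w_v,z\), omitting \(w_v\) if \(b=0\). Without its hanging edge, the first tree is dual to a bouquet of \(a-1\) loops. Insert this bouquet at a corner of \(w_u\) at \(u\), with the face of the root outside. Do the same at \(v\). The faces are now \(A\), and each face \(z\) has at most \(6+z/L\) corners.

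(ii) As long as \(b\ge1\) and two equal members remain besides the witnesses, remove them and decrease \(a,b\) by one. If we reach \(a\le1\), use (i). Otherwise put the witnesses in \(A_u\). The members of \(A_v\) are then distinct, so (T1) applies to both multisets.

Each removed pair \((z,z)\) is restored on an edge from \(u\) to \(v\). The length \(l\) of this edge is not an integer. If \(l<z\), replace the edge by parallel edges of lengths \(l,z-l,l\). If \(l>z\), shorten it by \(z\) and add loops of length \(z\) at \(u\) and at \(v\), one on each side of it. Both degrees increase by two, and the old perimeters are unchanged. The removed members are large, so a face \(z'\) gains at most \(z'/L\) corners in all.

(iii) If some member exceeds \(S/2\), the first construction in (i) works, and that face has \(|A|+1\) corners. Otherwise give one small member to \(A_u\), give another to \(A_v\) if \(b\ge1\), and deal the rest. A multiset that is dealt a small member has sum at least
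\[
 \tfrac12\bigl(S-L|A|-S/2\bigr)\ge S/5\ge2L^2|A|.
\]
By \eqref{eq:room}, (T2) applies.
\end{proof}

\begin{lemma}[Gluing along a face]\label{lem:glue}
Let metric graphs \(\Gamma,\Gamma'\) have faces of the same perimeter \(W\), with \(c\) and \(c'\) corners. Suppose that \(c(c')^2<W\), and that no edge of \(\Gamma'\) has the chosen face on both sides. Then some metric graph has exactly the vertices of \(\Gamma\) and \(\Gamma'\) and all their other faces.
\end{lemma}

\begin{proof}
There are \(W\) orientation-reversing identifications of the two boundaries that preserve lengths and colours. At most \(cc'\) of them match two corners. At most \(c/2\) edges of \(\Gamma\) have the chosen face on both sides. For each such edge and each pair of corners of \(\Gamma'\), at most two identifications put these corners on opposite sides of one point of the edge. Since \(cc'+c\binom{c'}2<W\), some identification avoids both events.

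Draw \(\Gamma'\) inside the face of \(\Gamma\), with its own chosen face outside. Collapse the annulus between them along segments joining identified points. Each collapsed set is a tree containing at most one vertex. So the quotient is a sphere, and the degrees of all vertices are unchanged.
\end{proof}

In this construction a face of \(\Gamma\) gains at most \(c'\) corners, and a face of \(\Gamma'\) at most \(c\).

\subsection{Realization of the triple}

\begin{proposition}[Dihedral case]\label{prop:dihedral}
There is no bad sequence with \(h=0\) and \(\gcd\lambda_3=1\) in which the parts of \(\lambda_1,\lambda_2\) different from \(2\) have sum \(o(d)\).
\end{proposition}

\begin{proof}
Call these parts vertices, and call the \(t\) parts of \(\lambda_3\) faces. The degrees \(m\) of the vertices satisfy
\begin{equation}\label{eq:euler}
 \sum(m-2)=2t-4,
\end{equation}
so \(t=o(d)\). Since \(d\) is odd, each colour has an odd number of vertices of odd degree.

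\medskip
\noindent\textbf{Step 1: two restrictions.}
Take two odd vertices of the same colour, of degrees \(m,m'\), and put \(j=(m+m')/2-1\). Suppose that some \(j\) faces have sum at most \(d/10\). Bound these faces by loops at the two vertices, join the vertices by an edge of arbitrary integer length, and mark the outer face. This gives partial realizations of cost zero in all even degrees in \([d/4,d/3]\). By Corollary~\ref{cor:primes}(b), we may therefore assume that
\begin{equation}\label{eq:heavy}
 \text{for every such pair, any \(j\) faces have sum greater than \(d/10\).}
\end{equation}
In particular \(j>t/10\), and each colour has at most one vertex of degree \(1\).

Suppose that \(t\) is bounded. By \eqref{eq:euler}, we may assume that \(t\) and the vertices are constant. Finitely many plane graphs have these vertices, and their perimeters are linear in their edge lengths. So the set of sums of nonrealizable vectors of faces is definable in Presburger arithmetic, and is eventually periodic \cite{GS}. It contains our degrees \(d\), which are eventually prime to the period. It therefore contains arbitrarily large primes, contrary to Corollary~\ref{cor:primes}(a). Hence we may assume \(t\to\infty\).

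If there are at least two small faces, we \emph{protect} two of them. Otherwise \(\lambda_3\) is pointed, because its gcd is one, and we protect its witnesses.

\medskip
\noindent\textbf{Step 2: the additional odd vertices.}
Let \(u,v\) be odd vertices of largest degree in the two colours, with degrees \(m_u\ge m_v\). Group the other odd vertices into \(r\) pairs, each of a single colour. Let \(n\) be the sum of \(m/2-1\) over the even vertices. Then \eqref{eq:euler} becomes
\begin{equation}\label{eq:faces}
 \frac{m_u+m_v}2+n+\sum_{\text{pairs}}(j-1)=t.
\end{equation}
If \(r=0\), go to Step 3. Otherwise each pair has \(t/10<j\le m_u-1\). So \eqref{eq:faces} shows that \(r\le11\) and \(j\le(2t+1)/3\). By \eqref{eq:heavy}, at least \(t/4\) faces exceed \(d/(10t)\).

By the pigeonhole principle, we can let \(H\) tend to infinity so slowly that \(H\le d/(10t)\), \(H=o(t)\), and only \(o(t)\) faces lie in \([\sqrt H,H]\). Call a face \emph{tiny} if it is less than \(\sqrt H\), and \emph{huge} if it exceeds \(H\). Set aside the protected faces and the \(\lceil t/100\rceil\) largest faces.

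Lower the degree \(m\) of each paired vertex in steps of \(4\), assigning it two equal tiny faces at each step. Continue while such faces are available and the new degree is at least \(m/10\). A vertex of final degree \(m_0\) has received at most \(3m_0\) pairs of faces. A pair of vertices with final degrees \(m_0\le m'_0\) still needs \(j_0=(m_0+m'_0)/2-1\ge1\) faces, and we can take these huge. Indeed, if the tiny pairs did not run out, only \(t/10+O(1)\) faces are needed. If they did, all but \(o(t)\) of the available faces are huge, and \(\sum j\le t-t/20+r\) by \eqref{eq:faces}.

Let \(z_1\le\cdots\le z_{j_0}\) be the huge faces of a pair. For an integer \(c\in[H/8,H/4]\), put \(l_0=c\) and \(l_i=z_i-l_{i-1}\). Then \(l_i\ge c\) for even \(i\), and \(l_i\ge H-c\) for odd \(i\). Join the two vertices by parallel edges of lengths \(l_0,\ldots,l_{m_0-1}\). At the second vertex add loops of lengths \(l_i+(-1)^ic\) for \(m_0\le i\le j_0\), each enclosing all earlier edges. The bounded faces are the \(z_i\), and the outer face is
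\[
 W=l_{j_0}+(-1)^{j_0}c\ge H/4.
\]
Different choices of \(c\) give different values of \(W\).

To restore a tiny pair \((s,s)\) at a vertex, add loops of length \(s\) on the two sides of an edge end there, and shorten that edge by \(s\). Use each edge end at most three times. All lengths remain positive, and \(W\) has at most \(14\) corners. We obtain metric graphs \(\Gamma_1,\ldots,\Gamma_r\), with temporary outer faces \(W_1,\ldots,W_r\).

\medskip
\noindent\textbf{Step 3: the even vertices.}
Let \(\mathcal Z\) be the multiset of unused faces. It contains the protected faces and has sum at least \(d/100\). It has \(n+\rho\) members, where \(\rho=(m_u+m_v)/2-r\ge1\). If \(r>0\), then \(\rho\to\infty\). If \(n=0\), put \(R^*=\mathcal Z\) and go to Step 4.

Otherwise we shall split \(\mathcal Z=A\sqcup R\), with \(|A|=n\), and choose a large \(z\in R\). Some small members of \(A\) may be attached to \(z\), reducing it to \(z'\). The rest of \(A\) will carry a rooted tree, with remainder \(w\). We then put
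\[
 W_0=w+z',\qquad R^*=(R\setminus\{z\})\sqcup\{W_0\}.
\]

\emph{Case 1: there is at most one small face.}
We use (T1) and \(z'=z\). If \(\rho\le2\), then \(n=t-\rho\) is large, and we put the witnesses in \(A\).

Let \(\rho\ge3\), and let the minimum \(\nu\) of \(\mathcal Z\) have multiplicity \(\mu\). If \(\mu=1\), let \(A\) consist of the \(n\) smallest members; then \(0<w<\min R\). If \(\mu\ge2\), put one copy of \(\nu\) in \(R\). Let \(A\) consist of the witness \(y\) and the \(n-1\) smallest other members. For \(n\le\mu\) we get \(w\equiv\pm y\pmod\nu\). For \(n>\mu\) the minimum of \(R\) is unique.

Thus \(A\) is pointed, and either \(R\) is pointed or \(\min R\) does not divide \(w\). If \(R\) is pointed, choose \(z\) outside its witnesses. If not, choose \(z\) so that a copy of \(\min R\) remains; then \(\min R\) does not divide \(W_0\). In both cases \(R^*\) is pointed.

\emph{Case 2: there are at least two small faces.}
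Let \(z\in R\) be the largest member of \(\mathcal Z\). Give one small face to \(A\), give another to \(R\) if \(\rho\ge2\), and deal the rest. Let \(S\ge d/200\) be the sum of the large members of \(\mathcal Z\). A multiset that is dealt a small face has been dealt large faces of sum at least \(S/2-z\).

If this happens to \(A\), then \(z\) and the large members of \(A\) other than the largest have sum at least \(\max(z,S/2-z)\ge S/4\). By \eqref{eq:room}, we can attach to them all small members of \(A\) but one. So in any event (T2) gives a rooted tree whose last vertex has no attachments. If it happens to \(R\), then \(R^*\) has sum at least \(S/4\). If not, \(R^*\) has a single member or exactly one small member.

In both cases, end the hanging edge at a new vertex \(W_0\), and join \(W_0\) to a leaf \(z'\). The result is a decorated chain. Suppose that \(s\) faces were attached to \(z\); then \(s<n\). Set aside some even vertices, and lower the degree of one more while keeping it at least \(4\), so that \(\sum(m/2-1)\) drops by \(s\). Apply Lemma~\ref{lem:subdivide} to the halves of the remaining degrees, with their colours and with the lowered vertex last. Let \(\Gamma_0\) be the dual metric graph. The lowered vertex lies on the face \(z'\). The last two edges of the chain carry no pendant edges, and all \(e_i\ge2\). So the construction adds at most two edges at each of \(W_0\) and \(z'\), and these faces of \(\Gamma_0\) have at most four corners.

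\medskip
\noindent\textbf{Step 4: assembly.}
Choose \(W_1,\ldots,W_r\) distinct and different from \(\min R^*\). If \(R^*\) is pointed, then so is \(R^*\sqcup\{W_1,\ldots,W_r\}\). This multiset has \((m_u+m_v)/2\) members. Its sum is odd, because \(d\) is odd and each \(\Gamma_i\) is a dessin of even degree. By Step 3 and \(t=o(d)\), it satisfies one of the hypotheses of Lemma~\ref{lem:two}. Let \(\Gamma\) be the resulting graph on \(u,v\).

Glue \(\Gamma_0\), if present, and then \(\Gamma_1,\ldots,\Gamma_r\) to \(\Gamma\) along the faces \(W_i\). No edge of \(\Gamma_i\) has \(W_i\) on both sides. Lemma~\ref{lem:glue} applies because
\[
 4^2\Bigl(6+\frac{2W_0}L\Bigr)<W_0,\qquad
 14^2\Bigl(10+14r+\frac{2W_i}L\Bigr)<W_i\quad(i\ge1).
\]
Finally suppose \(s>0\). Then \(s\le z/L^2\) and \(W_0\le2z\). The face \(z'\ge z/2\) now has at most \(10+14r+4z/L\) corners, so its boundary contains more than \(s\) regular points of each colour. Place the even vertices that were set aside at such points. Draw the \(s\) attached faces as loops inside \(z'\), at these vertices and at the lowered vertex. This restores all degrees and the perimeter \(z\). The triple is realized, a contradiction.
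\end{proof}

\section{The Euclidean cases}\label{sec:euclid}

Let \((a_1,a_2,a_3)\) be \((3,3,3)\), \((2,4,4)\) or \((2,3,6)\). A part of \(\lambda_i\) is \emph{irregular} if it differs from \(a_i\). When there are many irregular parts, the completion theorem applies. When there are few, we view covers as lattice points in a space of flat metrics, following Thurston \cite{Thurston}.

Let \(G\) be the group of \(a_3\)th roots of unity, \(\mathcal O=\ZZ[G]\subset\CC\), and \(E=\CC/\mathcal O\). We identify the target with \(E/G\), a flat sphere with cone angle \(2\pi/a_i\) at \(q_i\).

\begin{proposition}[Euclidean cases]\label{prop:euclid}
There is no bad sequence of genus-zero triples, none of them a Latt\`es triple, in which the multiplicity of \(a_i\) in \(\lambda_i\) is at least a fixed positive multiple of \(d\) for each \(i\).
\end{proposition}

\begin{proof}
The condition \(h=0\) can be written
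\begin{equation}\label{eq:gauss}
 \sum_{i=1}^3\ \sum_{e\in\lambda_i}\Bigl(1-\frac e{a_i}\Bigr)=2.
\end{equation}

\emph{Case 1: some \(e<a_i\) has unbounded multiplicity in \(\lambda_i\).}
We choose a flat sphere all of whose cone angles, with at most one exception, equal \(2\pi e/a_i\). For \(e/a_i=\frac16,\frac14,\frac13\), take the double of an isosceles triangle with base angles \(\pi e/a_i\). For \(e/a_i=\frac12,\frac23,\frac34,\frac56\), take \(E/\{\pm1\}\), the octahedron, the cube and the icosahedron, respectively.

After a similarity, all cone points develop into \(x+\mathcal O\), where \(x\in\CC\) lies over \(q_i\). The holonomy is generated by rotations about such points through multiples of \(2\pi/a_i\), so it lies in \(\mathcal O\rtimes G\). The developing map therefore descends to a cover of \(E/G\), say of degree \(M\), whose only irregular points are the cone points. Mark one cone point, choosing the exceptional one if there is one. Scaling by an integer \(j\) gives such a cover of degree \(Mj^2\). By Lagrange's theorem, every multiple of \(M\) is the degree of a union of at most four of these covers. Up to a fixed positive multiple of \(d\), these unions are partial realizations of cost zero. This contradicts Corollary~\ref{cor:primes}(b).

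\emph{Case 2: all these multiplicities are bounded.}
By \eqref{eq:gauss}, we may assume that the irregular parts are constant, and also that \(d\) is constant modulo \(24\). Let \(s\) be the number of parts \(e\in\lambda_i\) with \(a_i\nmid e\), counted over all \(i\). Each \(\lambda_i\) has one, since \(d\) is prime to \(6\). Such a part contributes at most \(1-1/a_i\) to \eqref{eq:gauss}, while the other irregular parts contribute negatively. So \(s=3\) would force a Latt\`es triple, and hence \(s\ge4\).

Fix a large prime \(p\equiv d\pmod{24}\). By Corollary~\ref{cor:primes}(a), a genus-zero cover of degree \(p\) has the same irregular parts. Its normalized pullback to \(E\) is a \(G\)-equivariant cover \(\varphi\colon X\to E\), connected because \(p\) is prime to \(|G|\). Let \(\Sigma\subset X\) be the set of points over the irregular points. Then \(\varphi\) is unramified outside \(\Sigma\). Let \(V\subset H^1(X,\Sigma;\CC)\) and \(V'\subset H^1(X;\CC)\) be the \(G\)-eigenspaces containing \(\omega=[\varphi^*dz]\). Let \(\mathcal M,\mathcal M'\) be their lattices of classes with periods in \(\mathcal O\). The map \(V\to V'\) is onto, and averaging over \(G\) shows that the image of \(\mathcal M\) contains \(12\mathcal M'\). The Chevalley--Weil formula gives \(\dim_\CC V'=s-2\ge2\).

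Take a \(G\)-invariant geodesic triangulation of \(X\) with vertex set \(\Sigma\). Each \(v\) in an open cone about \(\omega\) in \(V\) assigns new edge vectors to the triangles. This defines a translation surface with an action of \(G\) and the same cone angles. If moreover \(v\in\omega+\mathcal M\), integration gives an equivariant map to \(E\) that agrees with \(\varphi\) on \(\Sigma\). Its quotient by \(G\) is a cover with the same irregular parts. The degree of this cover is the ratio of areas, a quadratic form \(Q\) in the image of \(v\) in \(V'\). It remains to solve \(Q(v)=d\).

On \(H^1(X;\ZZ)\otimes\mathcal O\) the form \(Q\) is integer valued. Its bilinear form is the tensor product of the intersection forms of \(X\) and \(E\), so it is unimodular. The lattice \(\mathcal M'\) consists of the invariants of an isometric action of \(G\). For a prime \(l\ge5\), it is therefore an orthogonal summand over \(\ZZ_l\). Thus \(\mathcal M'\otimes\ZZ_l\) is unimodular of rank at least four, and it represents \(d\). For \(l=2,3\), the number \(d/p\) has a square root \(\eta\in1+12\ZZ_l\), and \(Q(\eta\omega)=d\).

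Proposition~\ref{prop:forms} now gives \(x\in\omega+12\mathcal M'\) with \(Q(x)=d\) and with \(x/\sqrt d\) as close to \(\omega/\sqrt p\) as we wish. Lift \(x\) to \(v\in\omega+\mathcal M\). The lattice \(\mathcal M\) meets the kernel of \(V\to V'\) in a lattice of full rank. So for large \(d\) the lift can be chosen in the open cone. The triple is realized, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
If no constant \(C\) works, there is a bad sequence of triples satisfying the hypotheses. We may assume that \(h=0\) throughout or that \(h\ge1\) throughout. By a diagonal argument, we may also assume that the multiplicity of each integer \(e\) in each \(\lambda_i\), divided by \(d\), converges. Let \(a_i\) be the least \(e\) for which the limit is positive, and put \(a_i=\infty\) if there is none. Order the partitions so that \(a_1\le a_2\le a_3\). Then
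\[
 \ell(\lambda_i)\le d/a_i+o(d).
\]
In Cases 1--3 we give partial realizations of cost at most \(h\) in all degrees \(n\le\delta'd\) divisible by a fixed integer, for a sufficiently small \(\delta'>0\). This contradicts Corollary~\ref{cor:primes}(b).

\emph{Case 1: \(\sum1/a_i<1\).}
Here \(h\) is at least a positive multiple of \(d\). Take \(n\) trivial sheets and mark all points over the \(q_i\). The cost is \(2n\).

\emph{Case 2: \(\sum1/a_i>1\).}
If \(a_1=1\), then \(a_2\) is finite. Take copies of the cyclic cover of degree \(a_2\) branched over \(q_2,q_3\), and mark the points over \(q_3\). If \(a_1\ge2\), take copies of the Galois cover of genus zero with ramification indices \((a_1,a_2,a_3)\), and mark one point on each. The cost is zero.

\emph{Case 3: \(\sum1/a_i=1\) and \(h\ge1\).}
For \((1,\infty,\infty)\), take the cyclic cover of degree \(n\) and mark the points over \(q_2,q_3\). For \((2,2,\infty)\), take the dihedral Galois cover of even degree \(n\) and mark the two points over \(q_3\). In the Euclidean cases, compose \(E\to E/G\) with a connected unramified cover of \(E\) of any degree, and mark one point. The cost is one.

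\emph{Case 4: \(\sum1/a_i=1\) and \(h=0\).}
For \((1,\infty,\infty)\), apply Proposition~\ref{prop:cyclic}. For \((2,2,\infty)\), the partitions \(\lambda_1,\lambda_2\) have \(o(d)\) parts equal to \(1\), and \(\ell(\lambda_3)=o(d)\). By \eqref{eq:euler}, their parts different from \(2\) have sum \(o(d)\), so Proposition~\ref{prop:dihedral} applies. The remaining three cases contradict Proposition~\ref{prop:euclid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The only candidate datum with fewer than three partitions is \(([d],[d])\), which is not Zieve-admissible. A Latt\`es triple has \(\sum(1-1/\lcm\lambda_i)=2\), so it is not Zieve-admissible either. Theorem~\ref{thm:three} therefore realizes every Zieve-admissible triple of degree \(d\), and Proposition~\ref{prop:reduction} extends this to any number of branch points.
\end{proof}

\end{document}
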